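# The two-phase problem for harmonic measure in arbitrary domains: the sharp Hölder exponent is 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega^\pm\subset\mathbb R^n$ be disjoint domains whose harmonic measures satisfy $\omega^-=h\,\omega^+$ with $\log h\in C^\alpha$. The existing regularity theory assumes that both domains are non-tangentially accessible (NTA). We remove all a priori assumptions on the domains. If $\alpha\ge 1/2$ or $n=2$, the harmonic measures are locally doubling. Their support is locally Ahlfors regular, and is a $C^{1,\alpha}$ hypersurface outside a closed set of locally finite $(n-2)$-dimensional Minkowski content. For $n\ge3$ the exponent $1/2$ is sharp. We construct two domains, with poles at infinity, such that $\log h\in C^\alpha$ for every $\alpha<1/2$, yet the common boundary has upper Minkowski dimension $n$ and contains a hyperplane of singular points.

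## 1. Introduction

### 1.1. Previous results

The two-phase problem asks what the density $h=d\omega^-/d\omega^+$ says about the common boundary of two domains.

For complementary NTA domains there is a detailed theory.

- Kenig and Toro [KT], Badger [B], and Badger, Engelstein and Toro [BET1] treated $\log h\in\mathrm{VMO}$. Blow-ups are zero sets of homogeneous harmonic polynomials, and the singular set has dimension at most $n-3$.
- For $\log h\in C^\alpha$, Engelstein [E] proved that the flat part of the boundary is $C^{1,\alpha}$.
- Badger, Engelstein and Toro [BET2] proved uniqueness of blow-ups and covered the singular set by $C^{1,\beta}$ manifolds for $\beta<\alpha/2$. They asked whether one can take $\beta=\alpha$.
- McCurdy [Mc] bounded the $(n-3)$-dimensional Minkowski content of the singular set.

In these works the NTA hypothesis supplies doubling, compactness and a bound on the vanishing order.

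For arbitrary domains, Azzam, Mourgoglou, Tolsa and Volberg [AMTV] proved that mutual absolute continuity implies rectifiability outside a set of harmonic measure zero. This gives no control of the exceptional set. Azzam and Mourgoglou [AM] extended the Kenig–Toro blow-up theorem to general domains, assuming that the measures are doubling.

We determine when Hölder continuity of $\log h$ alone controls the whole boundary.

### 1.2. New results

Let $U\subset\mathbb R^n$ be open and connected, with $n\ge2$, and let $0<\alpha<1$.

**Definition.** An *$\alpha$-pair* in $U$ consists of nonnegative subharmonic functions $u^+,u^-$, not both zero, such that $u^+u^-=0$ a.e. and the measures $\omega^\pm=\Delta u^\pm$ satisfy
$$\omega^-=h\,\omega^+,\qquad \log h\in C^\alpha(\Sigma),\qquad \Sigma:=\operatorname{supp}\omega^\pm\subset U .$$

This covers harmonic measure on any two disjoint domains $\Omega^\pm$.

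- For finite poles outside $U$, let $u^\pm$ be the Green functions extended by zero. After modification on a polar set they are subharmonic in $U$, and their Riesz measures are the harmonic measures [AG].
- By a *Green function with pole at infinity* we mean a positive harmonic function on an unbounded domain that vanishes continuously on the boundary. The corresponding harmonic measure is the Laplacian of its extension by zero.

Put $v_x=h(x)u^+-u^-$. Let $\Sigma_\infty$ be the set of $x\in\Sigma$ such that $\sup_{B_r(x)}(u^++u^-)=O(r^N)$ for every $N$. For $d\ge1$, let $\Sigma_d$ be the set of $x\in\Sigma$ at which
$$v_x(x+y)=P_x(y)+O(|y|^{d+\alpha})$$
for a nonzero homogeneous harmonic polynomial $P_x$ of degree $d$. Put $S=\bigcup_{2\le d<\infty}\Sigma_d$.

**Theorem A (partial regularity for every exponent).** For every $\alpha$-pair:

1. $\Sigma=\Sigma_1\cup S\cup\Sigma_\infty$, and $\Sigma_\infty$ is closed in $U$.
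2. $\Sigma_1$ is a $C^{1,\alpha}$ hypersurface, open and dense in $\Sigma$, and $\omega^\pm(\Sigma\setminus\Sigma_1)=0$.
3. The points where $\dim\{e:\partial_eP_x=0\}=j$ lie in countably many $j$-dimensional $C^{1,\alpha}$ manifolds. On $S$ one has $j\le n-2$.
4. For each compact $K\subset\Sigma\setminus\Sigma_\infty$ there are $C,r_0>0$ such that, for $x\in K$ and $0<\rho\le r\le r_0$:
   - (a) $\deg P_x\le C$, $\omega^\pm(B_{2r}(x))\le C\omega^\pm(B_r(x))$, and each set $\{u^\pm>0\}\cap B_r(x)$ contains a ball of radius $r/C$;
   - (b) $C^{-1}r^{n-1}\le\mathcal H^{n-1}(\Sigma\cap B_r(x))\le Cr^{n-1}$;
   - (c) $S\cap B_r(x)$ can be covered by $C(r/\rho)^{n-2}$ balls of radius $\rho$.

**Theorem B (full regularity).** Suppose $\alpha\ge1/2$ or $n=2$. Then $\Sigma_\infty=\emptyset$ and $\Sigma=\{u^++u^-=0\}$. In particular, (a)–(c) hold on every compact subset of $\Sigma$.

If moreover $U=B_2$, $\|\log h\|_{C^\alpha}\le\Gamma$ and $\sup_{B_2}(u^++u^-)\le\Lambda\sup_{B_1}(u^++u^-)$, then the constants for $K=\Sigma\cap\overline{B_1}$ depend only on $n,\alpha,\Gamma,\Lambda$.

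For harmonic measures, Theorem B shows that $\partial\Omega^+\cap U$ and $\partial\Omega^-\cap U$ both equal $\Sigma$ up to polar sets.

**Theorem C (sharpness).** For every $n\ge3$ there are disjoint connected open sets $\Omega^\pm\subset\mathbb R^n$ with the same boundary $\Sigma$, and Green functions $u^\pm$ with poles at infinity, such that $\omega^-=h\,\omega^+$, $\log h$ is bounded, and
$$|\log h(X)-\log h(X')|\le C|X-X'|^{1/2}\log^3\frac1{|X-X'|}\qquad\text{for }|X-X'|\le\tfrac12 .$$
Nevertheless $\Sigma_\infty$ contains a hyperplane. In every ball centered on that hyperplane, $\omega^\pm$ are not doubling, $\Sigma$ has infinite $\mathcal H^{n-1}$ measure, and $\Sigma$ has upper Minkowski dimension $n$.

Theorems B and C are the main results. Theorem A(3) also answers the question of [BET2] affirmatively. The positive and negative parts of $x_1x_2$ show that the dimension $n-2$ is optimal for pairs. Theorems A and B allow arbitrary poles; we do not claim a version of Theorem C with finite poles.

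### 1.3. Methods and credit

The Carleman estimate of §4 is of Koch–Tataru type [KoT]. Liu [L] recently used essentially this estimate, with smoothing at scale $|x|/\tau$, to prove unique continuation for scalar $C^{1/2}$ conductivities. Our error term is instead a singular measure on an unknown set, and we control it using its positivity.

The use of Whitney's theorem in §2 is classical; see [H], and [KLS, K] for related transmission problems. The covering argument of §3 uses ideas from [NV, LS, HJ].

Alternating between two directions of oscillation is the scheme of the counterexamples of Pliś [P] and Miller [Mi]. There one chooses a function and solves for the coefficients. Here the function must be exactly harmonic off its own zero set, so §5 needs a nonlinear construction.

We write $w_+=\max(w,0)$ and $w_-=\max(-w,0)$.

## 2. Points of finite order

Extend $\log h$ to $\mathbb R^n$ with $C^\alpha$ norm at most $\Gamma$. Constants in §§2–4 may depend on $n,\alpha,\Gamma$. All balls used have closure in $U$. "Dyadic" means an integer power of $2$.

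### 2.1. Harmonic replacement

**Lemma 2.1.** The functions $u^\pm$ are continuous and vanish on $\Sigma$. If $\mathcal P_B$ is the Poisson integral in $B=B_r(x)$, $r\le 1$, then
$$|v_x-\mathcal P_Bv_x|\le Cr^\alpha\,\mathcal P_B|v_x|\quad\text{in }B.\tag{2.1}$$

*Proof.* Upper semicontinuity and the sub-mean inequality make every point a Lebesgue point of $u^\pm$. Hence $u^+u^-=0$ everywhere.

The Riesz decomposition reads $u^\pm=\mathcal P_Bu^\pm-G_B\omega^\pm$, where $G_B$ is the Green potential. Since $u^+\ge0$,
$$|v_x-\mathcal P_Bv_x|=|G_B((h-h(x))\omega^+)|\le Cr^\alpha G_B\omega^+\le Cr^\alpha\mathcal P_Bu^+ .$$
This proves (2.1). For $y\in B_{r/2}(x)$ it gives
$$h(x)|u^+(y)-u^+(x)|+|u^-(y)-u^-(x)|=|v_x(y)-v_x(x)|\le C\Big(\frac{|y-x|}r+r^\alpha\Big)\sup_{\overline B}|v_x|.\tag{2.2}$$
So $u^\pm$ are continuous. If one is positive at $x$, the other vanishes near $x$, and therefore $x\notin\Sigma$. ∎

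Off $\Sigma$ both functions are harmonic. The strong maximum principle thus gives $U\cap\partial\{u^\pm>0\}\subset\Sigma$.

### 2.2. A recursion between scales

For $x\in\Sigma$ put $f_{x,r}(\theta)=v_x(x+r\theta)$. This is a nonzero element of $L^2(S^{n-1})$, by the maximum principle. Use normalized surface measure, and let $\pi_j$ project onto spherical harmonics of degree $j$. Applying (2.1) on $\partial B_{r/2}(x)$ and at $x$ gives
$$\Big\|f_{x,r/2}-\sum_j2^{-j}\pi_jf_{x,r}\Big\|+\|\pi_0f_{x,r}\|\le Cr^\alpha\|f_{x,r}\|.\tag{2.3}$$
Define
$$q_d(x,r)=\|\pi_{>d}f_{x,r}\|\,/\,\|\pi_{\le d}f_{x,r}\|\in[0,\infty].$$
If $q_d(x,r)\le Q$ and $r$ is small in terms of $d,Q$, then (2.3) gives
$$q_d(x,r/2)\le\tfrac23q_d(x,r)+C_{d,Q}r^\alpha,\qquad\|f_{x,r/2}\|\ge c_{d,Q}\|f_{x,r}\|.\tag{2.4}$$

Fix an integer $D$ and $0<\delta\le1/10$. Call $(x,r)$ *$d$-pinched* if $q_d(x,r)\le\delta$ and $q_{d-1}(x,r)>1/\delta$. In that case $\|f_{x,r}-\pi_df_{x,r}\|\le2\delta\|f_{x,r}\|$.

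There are $r_*=r_*(D,\delta)$ and a dyadic $\lambda=\lambda(\delta)<1$ with the following properties, for $d\le D$ and dyadic radii at most $r_*$.

- **(P1)** Each of the inequalities $q_d\le\delta$ and $q_d\le1/\delta$ passes from $r$ to $r/2$.
- **(P2)** If $q_d(x,r)\le1/\delta$, then $q_d(x,\lambda r)\le\delta$, and $q_d(x,s)\to0$ as $s\to0$.
- **(P3)** Put $p_s=s^{-d}\pi_df_{x,s}$. If $(x,s)$ is $d$-pinched for $r'\le s\le r$, then $\|p_{r'}-p_r\|\le Cr^\alpha\|p_r\|\le\delta\|p_r\|$.

The first two follow from (2.4). The third follows by iterating $\|p_{s/2}-p_s\|\le Cs^\alpha\|p_s\|$, which comes from (2.3). We decrease $r_*$ below when necessary.

**Lemma 2.2.** If $x\in\Sigma\setminus\Sigma_\infty$, then $q_d(x,r)\to0$ along dyadic $r$ for some $d$.

Conversely, suppose $x\in\Sigma$ has this property, and let $d$ be the least such integer. Then $d\geq1$ and $x\in\Sigma_d$. If $d\le D$ and $q_d(x,r_1)\le\delta$ for a dyadic $r_1\le r_*$, then $\|P_x\|\asymp r_1^{-d}\|f_{x,r_1}\|$ and
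$$|v_x(x+y)-P_x(y)|\le C\|P_x\|r_1^{-\alpha}|y|^{d+\alpha}\qquad(|y|\le r_1/2).\tag{2.5}$$

*Proof.* We have $\sup_{B_{r/2}(x)}|v_x|\le C\|f_{x,r}\|$. So if $x\notin\Sigma_\infty$, there is an integer $N$ with $\|f_{x,r/2}\|\ge2^{-N}\|f_{x,r}\|$ for arbitrarily small dyadic $r$. At such a small $r$, (2.3) gives $q_{N+1}(x,r)\le2^{N+1}$. Iterating (2.4) gives $q_{N+1}\to0$.

For the converse, (2.3) shows that $q_0\to\infty$, so $d\ge1$. By minimality, (P1) and (P2), the pair $(x,s)$ is $d$-pinched for all dyadic $s\le r_1$. By (P3), $p_s$ converges to a nonzero $P_x$ of the stated size, and $\|p_s-P_x\|\le Cs^\alpha\|P_x\|$.

Let $a(s)$ and $b(s)$ be the norms of $\pi_{>d}f_{x,s}$ and $\pi_{<d}f_{x,s}$, divided by $s^d\|P_x\|$. They are bounded, and (2.3) gives
$$a(s/2)\le\tfrac12a(s)+Cs^\alpha,\qquad b(s)\le\tfrac12b(s/2)+Cs^\alpha .$$
Since $\alpha<1$, iteration gives $a(s)+b(s)\le C(s/r_1)^\alpha$. Now (2.1) gives (2.5). ∎

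### 2.3. Proof of Theorem A(1)–(3)

The condition $q_d(x,r_1)<\delta$ is open in $x\in\Sigma$. Hence each $\Sigma_1\cup\dots\cup\Sigma_d$ is open in $\Sigma$. With Lemma 2.2 this proves (1).

The set $\Sigma_d$ is a countable union of sets $E$ of small diameter on which (2.5) holds uniformly. We also have
$$|v_x-v_{x'}|\le C|x-x'|^\alpha|v_x|.\tag{2.6}$$
So for $x,x'\in E$, the polynomials $P_x(\cdot-x)$ and $P_{x'}(\cdot-x')$ differ by at most $C|x-x'|^{d+\alpha}$ on $B_{|x-x'|}(x)$. Their derivatives of order $i$ therefore differ there by at most $C|x-x'|^{d+\alpha-i}$.

Whitney's extension theorem gives $\Psi\in C^{d,\alpha}$ with these Taylor polynomials on $E$. The $C^{1,\alpha}$ map $\nabla^{d-1}\Psi$ vanishes on $E$, and the kernel of its differential at $x$ is $\{e:\partial_eP_x=0\}$. The implicit function theorem proves (3). The bound $j\le n-2$ holds because a harmonic function of one variable is affine.

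Near a point of $\Sigma_1$ we may take $E$ to be all of $\Sigma$. Then $\Sigma$ lies in a $C^{1,\alpha}$ graph inside a small cylinder. If it omitted a point of the graph, its complement in the cylinder would be connected. One of $u^\pm$ would then vanish throughout the cylinder, which is impossible. So $\Sigma$ equals the graph there.

Finally, $\omega^\pm(B_r(x))\le Cr^{n-2}\sup_{B_{2r}(x)}u^\pm$. This is $o(r^n)$ on $\Sigma_\infty$, and $O(r^n)$ on the Lebesgue-null set $S$. Differentiation of measures gives $\omega^\pm(\Sigma\setminus\Sigma_1)=0$. Density of $\Sigma_1$ follows because $\Sigma=\operatorname{supp}\omega^\pm$. ∎

### 2.4. Proof of (a) and the lower bound in (b)

Let $K\subset\Sigma\setminus\Sigma_\infty$ be compact. By openness, $\deg P_x\le D$ on $K$ for some $D$. For any prescribed $\delta$, compactness and (P1) give a dyadic $r_1\le r_*$ such that
$$q_D(x,r_1)\le\delta\quad\text{for all }x\in\Sigma\text{ with }\operatorname{dist}(x,K)\le r_1.\tag{2.7}$$
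We use the value $\delta(n,D)$ from Proposition 3.1. All constants in Theorem A(4) will depend only on $n,\alpha,\Gamma,D,r_1$.

Write $f_r=f_{x,r}$ for dyadic $r\le r_1$. By (2.3) and (2.4),
$$c\|f_r\|\le\|f_{r/2}\|\le\tfrac34\|f_r\|.$$
Also $\frac12\|f_r\|^2\le\langle f_r,\pi_{\le D}f_r\rangle\le C\|f_r\|_{L^1}\|f_r\|$. The mean of $f_r$ is $O(r^\alpha\|f_r\|)$. Hence the means $m^\pm(r)$ of $u^\pm$ over $\partial B_r(x)$ are both comparable to $\|f_r\|$.

Jensen's formula says
$$m^\pm(r)=c_n\int_0^r\omega^\pm(B_s(x))s^{1-n}\,ds.$$
Using it at $2r$ gives $\omega^\pm(B_r(x))\le Cr^{n-2}\|f_r\|$. Subtracting its values at $r$ and $2^{-i}r$, for a large fixed $i$, gives the reverse inequality. This proves doubling.

On $\partial B_{r/2}(x)$, the function $v_x$ takes values of both signs of size at least $c\|f_r\|$. On $B_{3r/4}(x)$ it is within $Cr^\alpha\|f_r\|$ of a function whose gradient is at most $C\|f_r\|/r$. This gives the two balls in (a). Every segment joining these balls meets $\Sigma$, so projection gives the lower bound in (b). ∎

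## 3. The covering estimate

Put $Z_1=\Sigma\setminus\Sigma_\infty$ and $Z_2=S$. Together with (2.7), the next proposition gives the upper bound in (b) and statement (c). It therefore completes Theorem A.

**Proposition 3.1.** Given $D$, one can choose $\delta=\delta(n,D)$ and $r_*$ so that the following holds. Let $m\in\{1,2\}$, let $d\le D$, and let $\rho\le r\le r_*$ be dyadic. Suppose that $E\subset Z_m$ has diameter at most $r/4$ and $q_d(x,r)\le\delta$ on $E$. Then $E$ can be covered by $C(r/\rho)^{n-m}$ balls of radius $\rho$.

*Proof.* We use induction on $d$. If $d<m$, then $E$ is empty by (P2) and Lemma 2.2.

For $x\in E$, let $r_x$ be the largest dyadic $s\in(\rho,r]$ with $q_{d-1}(x,s)\le1/\delta$. Put $r_x=\rho$ if there is none. Then $(x,s)$ is $d$-pinched for $r_x<s\le r$.

It suffices to write $E=\bigcup E_i$, with numbers $R_i\ge\rho$ satisfying
$$\operatorname{diam}E_i\le CR_i,\qquad r_y\ge R_i/2\ \text{ on }E_i,\qquad\sum_iR_i^{n-m}\le Cr^{n-m}.\tag{3.1}$$
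Indeed, if $R_i\le4\rho/\lambda$, boundedly many $\rho$-balls cover $E_i$. Otherwise take a dyadic $s\in(R_i/4,R_i/2]$. By (P1) and (P2), $q_{d-1}(y,\lambda s)\le\delta$ on $E_i$. Split $E_i$ into boundedly many sets of diameter at most $\lambda s/4$ and apply the induction hypothesis. In both cases $C(R_i/\rho)^{n-m}$ balls suffice.

If every $r_x$ equals $r$, then (3.1) holds with one piece. Otherwise fix $x_0\in E$ with $r_{x_0}<r$. Write $P_{x,s}=\pi_df_{x,s}/\|\pi_df_{x,s}\|$, regarded as a homogeneous polynomial, and put $P=P_{x_0,r}$.

*Comparison of centers.* In this step constants depend only on $n,D$, provided $r_*$ is small. Let $x,y\in E$, $r_x<s\le r$ and $|x-y|\le s/4$. Put $e=(y-x)/s$. Pinching, (2.1) and (2.6) give
$$\Big|\frac{v_y(y+sz)}{\|f_{x,s}\|}-P_{x,s}(e+z)\Big|\le C\delta\qquad(|z|\le\tfrac12).\tag{3.2}$$
Suppose also $r_y<s$, and put $\mu=\|f_{y,s}\|/\|f_{x,s}\|$. Then
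$$|\mu P_{y,s}(z)-P_{x,s}(e+z)|\le C\delta(1+\mu)\qquad(|z|\le\tfrac12).$$
Comparing the terms of degrees $d$ and $d-1$ gives $\mu=1+O(\delta)$ and
$$\|P_{y,s}-P_{x,s}\|+\|\partial_eP_{x,s}\|\le C\delta.\tag{3.3}$$
Use this at $s=r$, together with (P3). We obtain $\|P_{x,s}-P\|\le C\delta$ whenever $r_x<s\le r$. Thus $P$ may replace $P_{x,s}$ in (3.2) and (3.3).

For $x\ne y$ we now always choose the dyadic $s$ with $1/8<|e|\le1/4$. Let $\eta=\eta(n,D)$ be a small constant, fixed in Case 1, and take $\delta\le\eta$.

*Case 1: $P$ is within $\eta$ of a unit homogeneous harmonic polynomial $P_0$ of degree $d$ that is invariant along an $(n-m)$-dimensional subspace $V$.*

Let $\Pi$ be the orthogonal projection onto $V$. We claim that
$$x,y\in E,\quad |x-y|\ge r_x\quad\Longrightarrow\quad|\Pi(x-y)|\ge|x-y|/2.\tag{3.4}$$
If this fails, then $\operatorname{dist}(e,V)\ge1/16$. Taking $z=0$ in (3.2) gives $|P_0(e)|\le C\eta$.

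If $m=1$, then $P_0$ is linear with kernel $V$. This is a contradiction for small $\eta$.

If $m=2$, then $P_0$ is a multiple of $\operatorname{Re}(z_1+iz_2)^d$ in suitable coordinates, so $|\nabla P_0(e)|\ge c$. For small dyadic $\vartheta$, (3.2) gives
$$f_{y,\vartheta s}(\theta)/\|f_{x,s}\|=\vartheta\nabla P_0(e)\cdot\theta+O(\vartheta^2+\eta).$$
Choose $\vartheta$ and then $\eta$ small. Then $q_1(y,\vartheta s)\le1$, so $y\in\Sigma_1$ by (P2). This contradicts $y\in S$ and proves (3.4).

On $V$ define the $1$-Lipschitz function
$$R(z)=\inf_{x\in E}(r_x+|\Pi x-z|).$$
It takes values in $[\rho,r]$ on $\Pi E$. By Vitali's lemma there are $z_i\in\Pi E$, with $R_i=R(z_i)$, such that the balls $B_{R_i/10}(z_i)$ are disjoint and the balls $B_{R_i/2}(z_i)$ cover $\Pi E$. Comparing volumes in $V$ gives $\sum R_i^{n-m}\le Cr^{n-m}$.

Let $E_i=E\cap\Pi^{-1}B_{R_i/2}(z_i)$. For $y\in E_i$ we have $r_y\ge R(\Pi y)\ge R_i/2$. Choose $x\in E$ with $r_x+|\Pi x-z_i|\le2R_i$. Then (3.4) gives $|x-y|\le5R_i$ for all $y\in E_i$. This proves (3.1).

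*Case 2: there is no such $P_0$.*

By compactness, the $(m+1)$-st singular value of $e\mapsto\partial_eP$ is at least $c(\eta,n,D)$. So there is a subspace $V$ of dimension $n-m-1$ with $\|\partial_eP\|\ge c\operatorname{dist}(e,V)$. Let $\Pi$ project onto $V$, and choose $\delta$ small in terms of $c$. By (3.3),
$$|\Pi(x-y)|\ge|x-y|/2\quad\text{whenever }|x-y|\ge\max(r_x,r_y).$$
For dyadic $s\in[\rho,r]$, a maximal $2s$-separated subset of $\{x\in E:r_x<2s\}$ therefore has at most $C(r/s)^{n-m-1}$ points.

For $y\in E$ put $R(y)=\inf_{x\in E}(r_x+|x-y|)\in[\rho,r_y]$. The balls of radius $4s$ about those points cover $\{y\in E:s\le R(y)<2s\}$. Take the resulting pieces as the $E_i$, with $R_i=s$. Since $\sum_s(r/s)^{n-m-1}s^{n-m}\le2r^{n-m}$, (3.1) follows. ∎

## 4. Proof of Theorem B

### 4.1. A Carleman estimate

On $\mathbb R_t\times S^{n-1}$ put
$$A=\big(-\Delta_S+(n-2)^2/4\big)^{1/2},\qquad \mathcal L=\partial_t^2-A^2.$$
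For $\tau\ge1$ let
$$\varphi=\tau(t+2e^{-t/2}),\qquad|z|_\tau=(\tau^2z^2+|\nabla z|^2)^{1/2}.$$
Here $\|\cdot\|$ is the $L^2$ norm on the cylinder, and $\|\cdot\|_*$ is the norm dual to $\psi\mapsto\||\psi|_\tau\|$.

**Lemma 4.1** (compare [L, Lemma 2.1]). If $z\in H^1$ has compact support in $\{t\ge2\}$, then
$$\|e^{-t/4}|z|_\tau\|\le C\tau^{1/2}\|e^\varphi\mathcal L(e^{-\varphi}z)\|_* .$$

*Proof.* Put $y=(\partial_t-\varphi'+A)z$, so that $e^\varphi\mathcal L(e^{-\varphi}z)=(\partial_t-\varphi'-A)y$.

The Fourier transform in $t$ and spherical harmonics give $\|y\|\le\|(\partial_t-\tau-A)y\|_*$. Also $\|(\tau-\varphi')y\|_*\le e^{-1}\|y\|$. Hence $\|y\|\le2\|e^\varphi\mathcal L(e^{-\varphi}z)\|_*$.

Integration by parts gives
$$\|y\|^2=\|\partial_tz\|^2+\|(A-\varphi')z\|^2+\tfrac\tau2\|e^{-t/4}z\|^2 .$$
Finally, $\|e^{-t/4}\nabla_Sz\|\le\|e^{-t/4}Az\|\le\|y\|+\tau\|e^{-t/4}z\|$. These bounds prove the lemma. ∎

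### 4.2. No points of infinite order when $\alpha\ge1/2$

Suppose $0\in\Sigma_\infty$. Nonnegative subharmonic functions lie in $H^1_{\rm loc}$ and satisfy Caccioppoli's inequality. So the functions
$$\tilde u^\pm(t,\theta)=e^{-(n-2)t/2}u^\pm(e^{-t}\theta)$$
decay faster than every exponential, in the $H^1$ norm on unit slabs. The measures $\mu^\pm=\mathcal L\tilde u^\pm$ are nonnegative, and $\mu^-=h\mu^+$.

Mollify $h$ on the cylinder at scale $1/\tau$. This gives a smooth $H$, bounded above and away from zero, with
$$|H-h|+\tau^{-1}|\nabla H|\le C\epsilon,\qquad\epsilon(t):=\tau^{-1/2}e^{-t/2}.$$
Put $w=H\tilde u^+-\tilde u^-$. Since $\tilde u^+=w_+/H$, we have $|\tilde u^+|_\tau\le C|w|_\tau$. For a test function $\Psi$,
$$\langle\mathcal Lw,\Psi\rangle=\int(H-h)\Psi\,d\mu^++\int\nabla H\cdot(\Psi\nabla\tilde u^+-\tilde u^+\nabla\Psi).$$
Positivity of $\mu^+$ lets us estimate the first term by testing with $\epsilon|\Psi|$:
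$$\Big|\int(H-h)\Psi\,d\mu^+\Big|\le C\int\epsilon|\Psi|\,d\mu^+\le-C\int\nabla(\epsilon|\Psi|)\cdot\nabla\tilde u^+ .$$
Consequently
$$|\langle\mathcal Lw,\Psi\rangle|\le C\int\epsilon\,|w|_\tau|\Psi|_\tau.\tag{4.1}$$

Let $\chi(t)$ be a cutoff supported in $[t_0,R+1]$ and equal to $1$ on $[t_0+1,R]$. Put $z=\chi e^\varphi w$, and use (4.1) with $\Psi=\chi e^\varphi\psi$. Lemma 4.1 gives
$$\|e^{-t/4}|z|_\tau\|\le C\|e^{-t/2}|z|_\tau\|+C\tau^{1/2}\|e^\varphi|w|_\tau\|_{L^2(\operatorname{supp}\chi')}.$$
Fix $t_0$, independent of $\tau$, so large that the first term on the right can be absorbed. Let $R\to\infty$. The contribution of $[R,R+1]$ vanishes by the rapid decay.

Since $\varphi'\ge\tau/2$, we obtain
$$\|e^{-t/4}(\tilde u^++\tilde u^-)\|_{L^2(t>t_0+2)}\le C\tau^{1/2}e^{-\tau/2},$$
with $C$ depending on the pair but not on $\tau$. Letting $\tau\to\infty$ shows that $u^\pm$ vanish near $0$. This contradicts $0\in\Sigma$.

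### 4.3. No points of infinite order when $n=2$

Let $B$ be a disc centered on $\Sigma$, and put $O=B\cap\{u^+>0\}$. The function $u^+$ is a weak barrier at each point of $B\cap\partial O$. By Bouligand's criterion, $O$ is regular for the Dirichlet problem.

Let $H\in C(\overline B)$ be harmonic in $O$ and equal to $h$ elsewhere. It is bounded above and away from zero.

For $s>0$ put $u_s=(u^+-s)_+$. For $\phi\in C_c^\infty(B)$, testing $\Delta H=0$ with $H\phi^2u_s^2$ gives
$$\int\phi^2u_s^2|\nabla H|^2\le4\int H^2|\nabla(\phi u_s)|^2.$$
Hence $u^+\nabla H\in L^2_{\rm loc}(B)$, and $u_s/H\to u^+/H$ in $H^1_{\rm loc}(B)$ as $s\to0$. Moreover,
$$\operatorname{div}(H^2\nabla(u_s/H))=H\Delta u_s\longrightarrow h\,\omega^+=\Delta u^-.$$
So $w=u^+/H-u^-$ solves $\operatorname{div}(a\nabla w)=0$ in $B$, where $a=H^2$ in $O$ and $a=1$ elsewhere.

By the Bers–Nirenberg representation (see [AIM]), a solution of a uniformly elliptic divergence-form equation in a disc has the form $\operatorname{Re}(F\circ\chi)$, with $F$ holomorphic and $\chi$ quasiconformal. Since $\chi^{-1}$ is locally Hölder and $w\not\equiv0$, the function $w$ cannot vanish to infinite order.

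### 4.4. The zero set and uniformity

Let $Z=\{u^++u^-=0\}$. The set $Z\setminus\Sigma$ is open, by the strong maximum principle, and is not all of $U$. If it were nonempty, a ball inside it would touch its boundary at a point $x\in\Sigma$. Then $P_x$ would vanish on a half-space, which is impossible. So $Z=\Sigma$.

Suppose the uniformity statement fails along a sequence of pairs, normalized by $\sup_{B_1}(u^++u^-)=1$. By (2.2), a subsequence of the triples $(u^+,u^-,h)$ converges locally uniformly to an $\alpha$-pair.

The limit has no points of infinite order. So there are $D$ and a dyadic $r_1\le\min(r_*,1/4)$ such that $q_D(\cdot,r_1)\le\delta(n,D)/2$ on its zero set in $\overline{B_{3/2}}$. Zeros of the approximating pairs accumulate only at zeros of the limit. Hence (2.7) holds for all late terms of the subsequence, with the same $D$ and $r_1$. This gives uniform constants, a contradiction. ∎

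## 5. Proof of Theorem C

It suffices to treat $n=3$ and take a product with $\mathbb R^{n-3}$. We use coordinates $(x,y,t)$ and fresh notation.

For smooth $g$, put
$$\mathcal K_gq=\Delta q-e^g\Delta(e^{-g}q)=2\nabla g\cdot\nabla q+(\Delta g-|\nabla g|^2)q.$$
Suppose that a continuous $v\in H^1_{\rm loc}$ solves
$$\Delta v=\mathcal K_gv_+.\tag{5.1}$$
Then $u^+=e^{-g}v_+$ and $u^-=v_-$ satisfy $\Delta u^-=e^g\Delta u^+$. Each is therefore harmonic where it is positive.

We will use a function $g$ of size $\varepsilon$ to turn $e^{-kt}\cos kx$ into a multiple of $e^{-k't}\cos k'y$. Up to logarithms, $k'/k$ is $1+\varepsilon$, and the conversion takes a slab of thickness $1/(\varepsilon k)$. Doubling the frequency thus takes thickness about $1/(\varepsilon^2k)$. These thicknesses are summable when $\varepsilon$ is slightly larger than $k^{-1/2}$.

### 5.1. One step

For a large integer $k$, put
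$$\varepsilon=k^{-1/2}\log^3k,\quad\ell=1/\varepsilon,\quad W=\ell\log^2k,\quad k'=k+\lfloor k/W\rfloor,\quad\kappa=k'/k.$$
Thus $0<\kappa-1\le1/W=o(\varepsilon)$.

We rescale by $k$ and work on $\mathcal C=(\mathbb R/2\pi k\mathbb Z)^2\times\mathbb R$. "Even" means real-valued and even in each of $x$ and $y$. Put
$$L=e^t\Delta e^{-t}=\Delta-2\partial_t+1,$$
$$K_gq=e^t\mathcal K_g(e^{-t}q)=2\operatorname{div}(q\nabla g)-(\Delta g+|\nabla g|^2+2\partial_tg)q.$$
When $\|g\|_{C^2}\le1$, the operator $K_g:L^p\to W^{-1,p}$ has norm at most $C\|g\|_{C^2}$. The functions
$$\Phi_1=\cos x,\qquad\Phi_2=e^{(1-\kappa)t}\cos\kappa y$$
satisfy $L\Phi_i=0$.

**Proposition 5.1.** There are $M,C$ such that the following holds for all large $k$. Let $f$ be continuous and even, supported in $\{|t|\le5\ell\}$, with $|f|\le k^{-M}$. Then there are an even continuous $w\in H^1_{\rm loc}(\mathcal C)$, a smooth real $g$ supported in $\{|t|\le3\ell\}$, and $c\in[1/2,2]$ such that:

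1. $Lw=K_gw_++f$, $|w|\le C$, and $\|g\|_{C^2}\le C\varepsilon$.
2. $|w-\Phi_1|\le k^{-1}e^{-\varepsilon|t|}$ for $t\le-2\ell$, and $|w-c\Phi_2|\le k^{-1}e^{-\varepsilon t}$ for $t\ge2\ell$.
3. $w>0$ when $(x,\kappa y)\in(2\pi\mathbb Z)^2$, and $w<0$ when $(x,\kappa y)\in(\pi+2\pi\mathbb Z)^2$.

Both $w$ and $c$ depend continuously on $f$ in the uniform norm.

The forcing $f$ will absorb the tails of neighboring steps. The proof occupies §§5.2–5.5.

### 5.2. Inverting $L$

Horizontal Fourier frequencies are $\xi\in k^{-1}\mathbb Z^2$. On frequency $\xi$,
$$L=(\partial_t-1-|\xi|)(\partial_t-1+|\xi|).$$
Put $E_\xi=e^{(1-|\xi|)t+i\xi\cdot(x,y)}$, so that $LE_\xi=0$.

Let $F\in H^{-1}$ have compact support and frequencies in a set $\Xi$. Suppose $|\lambda|\le1/4$, and suppose the *gap* between $1+\lambda$ and $\{|\xi|:\xi\in\Xi\}$ is at least $\delta\in(0,1]$. The Fourier transform gives a unique solution $G_\lambda F\in e^{-\lambda t}H^1$ of $LG_\lambda F=F$ with frequencies in $\Xi$, and
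$$\|e^{\lambda t}G_\lambda F\|_{H^1}\le C\delta^{-1}\|e^{\lambda t}F\|_{H^{-1}}.\tag{5.2}$$
For two admissible weights $\lambda<\lambda'$,
$$G_\lambda F-G_{\lambda'}F=\sum_{1+\lambda<|\xi|<1+\lambda'}m_\xi(F)E_\xi,\qquad m_\xi(F)=-\frac1{2|\xi|}\int e^{(|\xi|-1)t}\widehat F(\xi,t)\,dt.\tag{5.3}$$
Indeed, when $|\xi|>1+\lambda$ the Green kernel is $-e^{t-|\xi||t|}/(2|\xi|)$. When $0<|\xi|<1+\lambda$, one adds $e^{(1-|\xi|)t}/(2|\xi|)$.

Since $k^2|\xi|^2$ is an integer, every weight is within $k^{-2}$ of one whose gap is at least $ck^{-2}$ for all frequencies. We call such weights *regular*.

### 5.3. An exact periodic transition

Choose a smooth $\beta(x,Y)\ge0$ that is even and $2\pi$-periodic in each variable, vanishes near $(\pi\mathbb Z)^2$, and is positive at $(\pi/2,\pi/2)$. Put
$$\Psi=\beta\cdot(\cos Y-\cos x).$$
Choose $0\le\eta\in C_c^\infty(-1,1)$ with integral $1$.

**The averaged equation.** On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, let
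$$F_{a,b}=a\cos x+b\cos Y,\qquad\nu_{a,b}=(\Delta+1)(F_{a,b})_+=|\nabla F_{a,b}|\,\mathcal H^1|_{\{F_{a,b}=0\}}.$$
For a parameter $s\ge0$, consider
$$\frac d{d\tau}(a,b)=\frac{s\eta(\tau)}{4\pi^2}\int_{\mathbb T^2}\Psi\cdot(\cos x,\cos Y)\,d\nu_{a,b},\qquad(a,b)(-2)=(1,0).\tag{5.4}$$
Integration by parts shows that the right side is Lipschitz in $(a,b)$.

If $(a,b)=(\cos\theta,\sin\theta)$, then $(\cos x,\cos Y)$ is a multiple of $(-\sin\theta,\cos\theta)$ on the support of $\nu_{a,b}$. So the solution stays on the unit circle, and
$$\theta'=\frac{s\eta}{4\pi^2}(\cos\theta+\sin\theta)\int\beta\,(\cos^2x+\cos^2Y)\,d\nu_{a,b}.$$
The integral is positive, because a regular nodal curve passes through $(\pi/2,\pi/2)$. Thus $\theta$ is nondecreasing and stays in $[0,3\pi/4)$. Fix $s_0$ so large that $\theta(2)>\pi/2$ when $s=s_0$.

**Exact solutions.** For $0\le s\le s_0$ put
$$g_*=s\varepsilon\,\eta(\varepsilon t)\Psi(x,\kappa y).$$
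By (5.2), there is a constant $N\ge1$ such that $G_\lambda K_{g_*}$ has norm at most $1/2$ on $e^{-\lambda t}L^2$ whenever the gap is at least $N\varepsilon$. This applies to functions with frequencies in any one coset of $\mathbb Z\times\kappa\mathbb Z$, since $K_{g_*}$ preserves that class.

In this subsection we use even functions with periods $2\pi$ and $2\pi/\kappa$, and take norms over one period cell. The possible values of $|\xi|$ are $0$, $1$, $\kappa$, and numbers exceeding $\sqrt2$.

Take $\lambda=-N\varepsilon$. The contraction principle gives a solution of
$$w_*=\Phi_1+G_\lambda F_*,\qquad F_*=K_{g_*}(w_*)_+,$$
depending continuously on $s$. It satisfies $\|w_*\|_{L^2(|t|<3\ell)}\le C\ell^{1/2}$, and hence $\|F_*\|_{H^{-1}}\le C\varepsilon^{1/2}$.

Apply (5.3) with the weights $\pm1/4$, followed by interior estimates. We find
$$w_*=\begin{cases}\Phi_1+O(e^{-|t|/8}),&t\le-2\ell,\\ A(s)\Phi_1+c_*(s)\Phi_2+O(e^{-t/8}),&t\ge2\ell,\end{cases}\tag{5.5}$$
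where $A$ is continuous and $A(0)=1$.

**Convergence to the averaged equation.** Write
$$w_*=a(t)\cos x+b(t)\cos\kappa y+w^\perp,$$
where $w^\perp$ contains the other frequencies. By (5.3), $w^\perp$ can be computed with weight $0$, so $\|w^\perp\|_{H^1}\le C\varepsilon^{1/2}$. Inverting the factor $\partial_t-1-|\xi|$ on the two main modes gives
$$\|a'\|_{L^2}+\|b'+(\kappa-1)b\|_{L^2}\le C\varepsilon^{1/2}.$$
Thus $(a,b)$, as a function of $\tau=\varepsilon t$, is bounded in $H^1(-3,3)$. As $k\to\infty$, it has uniformly convergent subsequences, along which we may assume that $s$ converges.

On the unit slab around any $|t_1|\le5\ell/2$, the function $w_*$ is within $C\varepsilon^{1/2}$ in $H^1$ of $F_{a(t_1),b(t_1)}(x,\kappa y)$. Its equation gives $|\Delta w_*|\le C(|w_*|+|\nabla w_*|)$. Interior $W^{2,p}$ estimates therefore bound $w_*$ uniformly in $C^{1,1/2}$. By interpolation, the difference is $o(1)$ in $C^1$ for $|t_1|\le2\ell$.

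Test the equation against $\phi(\varepsilon t)\cos x$, with $\phi\in C_c^\infty(-2,2)$. The formal adjoints satisfy
$$L^*(\phi\cos x)=2\varepsilon\phi'\cos x+o(\varepsilon),$$
$$K_{g_*}^*(\phi\cos x)=-s\varepsilon\eta\phi\,(\Delta_{x,Y}+1)(\Psi\cos x)+o(\varepsilon).$$
The same formulas hold for $\cos Y$, where $Y=\kappa y$, because $\kappa-1=o(\varepsilon)$. Hence every subsequential limit solves (5.4). The initial condition comes from (5.5).

It follows that $A(s_0)<0$ for large $k$. **Fix $s=s(k)$ with $A(s)=0$.** Every limit then has $\theta(2)=\pi/2$. Consequently $c_*\to1$, and on each unit slab in $\{|t|\le2\ell\}$,
$$w_*=\cos\theta\cos x+\sin\theta\cos\kappa y+o(1)\quad\text{in }C^1,\qquad\text{for some }\theta\in[0,\pi/2].\tag{5.6}$$

From now on we work on $\mathcal C$. We write $X\lesssim Y$ for $X\le k^CY$, with $C$ independent of $k$.

For $a^2+b^2=1$, the functions $F_{a,b}$ and $\nabla F_{a,b}$ can vanish together only on $(\pi\mathbb Z)^2$. So (5.6) gives $|w_*|+|\nabla w_*|\ge c>0$ on a fixed neighborhood of $\operatorname{supp}g_*$. Together with the $C^{1,1/2}$ bound, this yields
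$$\big|\{|w_*|\le\delta\}\cap\operatorname{supp}g_*\big|\lesssim\delta\qquad(\delta>0).\tag{5.7}$$

### 5.4. Removing unwanted modes

A general forcing excites many modes with $|\xi|$ near $1$. We cancel them by changing $g$ in the slabs
$$I_-=\{-2\ell-1<t<-2\ell\},\qquad I_+=\{2\ell<t<2\ell+1\}.$$
Put $p=\Phi_1$ on $I_-$ and $p=c_*\Phi_2$ on $I_+$. Note that $K_\gamma=[L,\gamma]-|\nabla\gamma|^2$, where $[L,\gamma]q=L(\gamma q)-\gamma Lq$.

**Lemma 5.2.** Fix one of the slabs $I_\pm$. Let $P=\sum c_\xi E_\xi$, where all frequencies satisfy $||\xi|-1|\le60N\varepsilon$. Assume also that they satisfy $|\xi_1|\ne1$ in the case of $I_-$, and $|\xi_2|\ne\kappa$ in the case of $I_+$.

Then there are $\gamma\in C_c^\infty(I_\pm)$ and $Z$, possibly complex-valued and depending linearly on $P$, such that $LZ=[L,\gamma]p_+$ and
$$\|\gamma\|_{C^2}+\sup e^{|t\mp2\ell|/20}\,|Z-1_{\{t>\pm2\ell\}}P|\lesssim\max|c_\xi|.$$

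*Proof.* Translate $t$ so that $\pm2\ell$ becomes $0$. This changes $p$ and the $c_\xi$ by factors bounded above and below. In the slab, $\nu=Lp_+$ is surface measure on the nodal planes of $p$, multiplied by a function of $t$ comparable to $1$.

We treat $I_-$, where these planes are $x\in\pi/2+\pi\mathbb Z$. For $I_+$, replace $\xi_1$ by $\xi_2/\kappa$ throughout.

Choose regular weights $\lambda_\pm$ within $k^{-2}$ of $\pm1/10$. Put
$$\Xi=\{\xi:1+\lambda_-<|\xi|<1+\lambda_+,\ |\xi_1|\ne1\},\qquad E_\xi^*=e^{(|\xi|-1)t+i\xi\cdot(x,y)}.$$
Fix a nonzero smooth bump $\zeta(t)\ge0$ supported in the slab. Consider the Gram matrix of $(E_\xi^*)_{\xi\in\Xi}$ in $L^2(\zeta\nu)$.

Two of these functions are orthogonal unless $\xi-\xi'\in2\mathbb Z\times\{0\}$. Since $|\xi|<5/4$, the matrix has blocks of size at most two.

In a block of size two, the condition $|\xi_1|\ne1$ forces $|\xi|\ne|\xi'|$. Hence $||\xi|-|\xi'||\ge ck^{-2}$. On the nodal planes, the ratio of the two functions is $-e^{(|\xi|-|\xi'|)t}$. The least eigenvalue of the block is therefore at least $ck^{-4}$. So the inverse Gram matrix has norm $\lesssim1$.

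The moment $m_\xi(-\gamma\nu)$ equals $(2|\xi|)^{-1}(2\pi k)^{-2}\int\gamma\overline{E^*_\xi}\,d\nu$. We can thus find $\gamma=\zeta\sum_{\xi\in\Xi}d_\xi E_\xi^*$, of the required size, such that
$$m_\xi(-\gamma\nu)=c_\xi\qquad(\xi\in\Xi),$$
where missing coefficients $c_\xi$ are zero. The frequencies of $\gamma\nu$ lie in $\Xi+2\mathbb Z\times\{0\}$, so none has $|\xi_1|=1$. By (5.3),
$$Z:=\gamma p_++G_{\lambda_-}(-\gamma\nu)=\gamma p_++G_{\lambda_+}(-\gamma\nu)+P.$$
This solves the equation. The pointwise bounds follow from (5.2) and interior estimates, since $|[L,\gamma]p_+|\le C\|\gamma\|_{C^2}$. ∎

Let $\mathcal X$ be the Banach space of even $F\in W^{-1,4}(\mathcal C)$ supported in $\{|t|\le5\ell\}$. Put $\sigma=1_{\{w_*>0\}}$.

**Lemma 5.3.** There is a linear map $F\mapsto(z,\gamma,c_1)$ on $\mathcal X$, with $z$ even and continuous, $\gamma\in C_c^\infty(I_-\cup I_+)$ even, and $c_1\in\mathbb R$, such that
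$$\|\gamma\|_{C^2}+|c_1|+\sup e^{\varepsilon|t|}|z-1_{\{t>0\}}c_1\Phi_2|\lesssim\|F\|_{\mathcal X},\tag{5.8}$$
$$\|Lz-K_{g_*}(\sigma z)-[L,\gamma]p_+-F\|_{\mathcal X}\lesssim e^{-\ell/20}\|F\|_{\mathcal X}.\tag{5.9}$$

*Proof.* We have $\|F\|_{H^{-1}}\lesssim\|F\|_{\mathcal X}$. Decompose $F=\sum F_Q$ according to the cosets $Q$ of $\mathbb Z\times\kappa\mathbb Z$ in $k^{-1}\mathbb Z^2$. Both $K_{g_*}$ and multiplication by $\sigma$ preserve this decomposition.

Each coset has at most $25$ points with $|\xi|\le2$. So for each $Q$, and for either prescribed sign, there is a weight $\lambda_Q$ with gap at least $N\varepsilon$ and $\varepsilon\le|\lambda_Q|\le60N\varepsilon$. Choose $\lambda_Q<0$ if $Q\subset\mathbb Z\times\mathbb R$, and $\lambda_Q>0$ otherwise.

A Neumann series solves
$$z_Q=G_{\lambda_Q}\big(F_Q+K_{g_*}(\sigma z_Q)\big).$$
The weights are comparable to $1$ on $\{|t|\le5\ell\}$. Hence the expression in parentheses has $H^{-1}$ norm at most $C\|F_Q\|_{H^{-1}}$.

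Let $z'$ be the sum of the $z_Q$ with $\lambda_Q<0$, and $z''$ the sum of the others. Apply (5.3) with regular weights in $[\varepsilon,2\varepsilon]$ and $[-2\varepsilon,-\varepsilon]$, respectively. We obtain
$$|z'-1_{\{t>0\}}P'|+|z''-1_{\{t<0\}}P''|\lesssim e^{-\varepsilon|t|}\|F\|_{\mathcal X}\qquad(|t|\ge6\ell).$$
Here $P'$ and $P''$ are combinations of the $E_\xi$ with $||\xi|-1|\le60N\varepsilon$, with coefficients $\lesssim\|F\|_{\mathcal X}$. The frequencies of $P'$ have $\xi_1\in\mathbb Z$, and those of $P''$ have $\xi_1\notin\mathbb Z$.

The sum $z'+z''$ solves $(L-K_{g_*}\sigma)(z'+z'')=F$. Since $4>3$, the De Giorgi–Moser estimates [GT, Theorems 8.17 and 8.24] show that it is continuous, and that $|z'+z''|\lesssim\|F\|_{\mathcal X}$ on $\{|t|\le6\ell\}$.

Apply Lemma 5.2 in $I_-$ to $P''$, obtaining $(Z'',\gamma'')$. The only frequencies of $P'$ with $|\xi_2|=\kappa$ are $(0,\pm\kappa)$. Apply Lemma 5.2 in $I_+$ to the rest of $P'$, obtaining $(Z',\gamma')$. Put
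$$z=z'+z''-Z'+(Z''-P''),\qquad\gamma=\gamma''-\gamma'.$$
This cancels $P''$ at $-\infty$, and all of $P'$ except the modes $(0,\pm\kappa)$ at $+\infty$.

The error in the equation is $-K_{g_*}(\sigma(Z''-P''-Z'))$. It satisfies (5.9), because $\operatorname{supp}g_*$ is at distance at least $\ell$ from both slabs.

Finally, take real parts and average over the reflections in $x$ and $y$. These operations preserve the equation and the estimates. They turn the surviving modes into $c_1\Phi_2$. ∎

### 5.5. Proof of Proposition 5.1

For $F\in\mathcal X$, take $(z,\gamma,c_1)$ from Lemma 5.3 and define
$$\mathcal F(F)=L(w_*+z)-K_{g_*+\gamma}(w_*+z)_+\in\mathcal X .$$
Then $\mathcal F(0)=0$. The supports of $g_*$ and $\gamma$ are disjoint. So $\mathcal F(F)-F$ is the linear error in (5.9) plus
$$-K_{g_*}\mathcal N(z)-K_\gamma\big((w_*+z)_+-p_+\big)+|\nabla\gamma|^2p_+,$$
where $\mathcal N(z)=(w_*+z)_+-(w_*)_+-\sigma z$.

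If $|z|,|\tilde z|\le\delta$, then
$$|\mathcal N(z)-\mathcal N(\tilde z)|\le|z-\tilde z|\,1_{\{|w_*|\le\delta\}}.$$
We estimate this in $L^4$ using (5.7). On $I_\pm$ we have $|w_*-p|\le Ce^{-\ell/4}$, by (5.5). Together with (5.8), these facts show that on the ball $\|F\|_{\mathcal X}\le\rho$,
$$\operatorname{Lip}(\mathcal F-\mathrm{Id})\lesssim\rho^{1/4}+e^{-\ell/20}.$$

Take $\rho=k^{-M'}$, with $M'$ a large fixed number. For large $k$ the Lipschitz constant is at most $1/2$. So for $\|f\|_{\mathcal X}\le\rho/2$, the equation $\mathcal F(F)=f$ has a unique solution in the ball, depending continuously on $f$. This includes all $f$ in the proposition if $M$ is large.

Put $w=w_*+z$, $g=g_*+\gamma$ and $c=c_*+c_1$. For large $M'$, properties 1–3 follow from (5.5), (5.6) and (5.8). ∎

### 5.6. Joining infinitely many steps

Take $k_0$ large and put $k_{j+1}=k_j'$. Let $\varepsilon_j,\ell_j,W_j$ be the corresponding parameters. Set
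$$t_0=0,\qquad t_{j+1}=t_j+W_j/k_j,\qquad l_j=\ell_j/k_j.$$
Since $W_j/k_j\asymp(k_{j+1}-k_j)/(k_j\log^2k_j)$, the $t_j$ increase to a finite limit $T$, and
$$T-t_j\asymp1/\log k_j.\tag{5.10}$$

We regard a function on the $j$-th cylinder as a function on $\mathbb R^3$ by evaluating it at $k_j(x,y,t-t_j)$ for even $j$, and at $k_j(y,x,t-t_j)$ for odd $j$. Write $x_j=x$ for even $j$ and $x_j=y$ for odd $j$.

Let $\mathcal B_j$ consist of the even functions on the $j$-th cylinder that are supported in $\{|t|\le5\ell_j\}$ and have supremum norm and Lipschitz constant at most $k_j^{-M}$. This set is convex and compact in the uniform norm.

Given $(f_j)\in\prod\mathcal B_j$, Proposition 5.1 supplies $w_j,g_j,c_j$. Define
$$a_0(t)=e^{-k_0t},\qquad a_{j+1}(t)=c_ja_j(t_j)e^{-k_{j+1}(t-t_j)},$$
$$V_j=a_jw_j,\qquad H_j=a_j\cos(k_jx_j).$$
Each $H_j$ is harmonic. The incoming and outgoing main terms of $V_j$ are $H_j$ and $H_{j+1}$. Also
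$$\Delta V_j=\mathcal K_{g_j}(V_j)_++k_j^2a_jf_j .$$
Since $(k_{j+1}-k_j)(t_{j+1}-t_j)\le1$, we have $a_{j+1}\asymp a_j$ on $[t_j,t_{j+1}]$.

Let $\chi_j^+(t)$ rise smoothly from $0$ to $1$ on $[t_j+4l_j,t_j+5l_j]$. Let $\chi_j^-(t)$ fall from $1$ to $0$ on $[t_{j+1}-5l_{j+1},t_{j+1}-4l_{j+1}]$. Both are rescalings of a fixed profile. Put $v=V_0$ for $t\le0$, and
$$v=H_{j+1}+\chi_j^-(V_j-H_{j+1})+\chi_j^+(V_{j+1}-H_{j+1})\qquad(t_j\le t\le t_{j+1}).$$
Then $v=V_j$ when $|t-t_j|\le4l_j$. With $g=\sum g_j$, we have on $\{t<T\}$
$$\Delta v-\mathcal K_gv_+=\sum_jk_j^2a_j(f_j-\tilde f_j),$$
where
$$-k_j^2a_j\tilde f_j=[\Delta,\chi_j^+](V_{j+1}-H_{j+1})+[\Delta,\chi_{j-1}^-](V_{j-1}-H_j).$$
The last term is absent for $j=0$.

On the $j$-th cylinder, $\tilde f_j$ is even and supported in $\{4\ell_j\le|t|\le5\ell_j\}$. The tails appearing in it are harmonic there. They are evaluated at rescaled distance at least $W_{j\pm1}/2$ from the centers of their own steps. Since $\varepsilon W=\log^2k$, Proposition 5.1(2) and interior estimates give
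$$\|\tilde f_j\|_{C^1}\le Ce^{-(\log^2k_j)/3}\le k_j^{-M},$$
provided $k_0$ is large.

Moreover, $\tilde f_j$ depends only on $f_{j-1},f_j,f_{j+1}$, and does so continuously. Thus $(f_j)\mapsto(\tilde f_j)$ is a continuous self-map of $\prod\mathcal B_j$. The Schauder–Tychonoff theorem gives a fixed point. For this choice, $v$ solves (5.1) exactly on $\{t<T\}$.

### 5.7. Verification of Theorem C

Extend $v$ and $g$ by zero for $t\ge T$. Put
$$\Omega^\pm=\{\pm v>0\},\qquad u^+=e^{-g}v_+,\qquad u^-=v_-,\qquad h=e^g.$$

**The measures.** We have $a_{j+1}(t_{j+1})\le2e^{-W_j}a_j(t_j)$, and $|v|\le Ca_j(t_j)$ on $[t_j,t_{j+1}]$. By (5.10), $v=O(|T-t|^m)$ near $\{t=T\}$ for every $m$.

The functions $u^\pm$ are continuous, nonnegative, and harmonic where positive. So they are subharmonic on $\mathbb R^3$. By the decay just proved, their Riesz measures do not charge $\{t=T\}$. Hence $\omega^-=h\,\omega^+$ everywhere. The strong maximum principle gives $\partial\Omega^\pm=\operatorname{supp}\omega^\pm$, so the two boundaries are the same set $\Sigma$.

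**The density.** The $g_j$ have disjoint supports, with $|g_j|\le C\varepsilon_j$ and $|\nabla g_j|\le C\varepsilon_jk_j$. For $r=|X-X'|\le1/2$,
$$|g(X)-g(X')|\le C\sup_j\min(\varepsilon_j,\varepsilon_jk_jr)\le Cr^{1/2}\log^3(1/r).$$

**Connectedness.** On every component of $\Omega^+$, the coordinate $t$ is unbounded below. Otherwise the restriction of $u^+$ to that component, extended by zero, would be a nonzero bounded subharmonic function supported in a slab. The Phragmén–Lindelöf principle excludes this.

For very negative $t$, the function $v/a_0$ is $C^1$-close to $\cos k_0x$. So every point of $\Omega^+$ there is joined within $\Omega^+$ to one of the vertical lines $\{k_0x\in2\pi\mathbb Z,\ y=0\}$.

By Proposition 5.1(3), these lines stay in $\Omega^+$ up to $t=2l_0$. There they all meet the line $\{y=0,\ t=2l_0\}$, which lies in $\Omega^+$ by Proposition 5.1(2). Thus $\Omega^+$ is connected. The same argument applies to $\Omega^-$, using $k_0x\in\pi+2\pi\mathbb Z$ and $k_1y=\pi$.

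**Size of the boundary.** Consider the slab
$$J_j=\{t_j+5l_j\le t\le t_{j+1}-5l_{j+1}\}.$$
Its thickness is at least $W_j/(2k_j)$. In it,
$$|v/a_{j+1}-\cos(k_{j+1}x_{j+1})|\le\tfrac12 .$$
So every segment in $J_j$ of length $2\pi/k_{j+1}$ in the direction $x_{j+1}$ meets $\Sigma$.

It follows that $\{t=T\}\subset\Sigma$, and hence $\{t=T\}\subset\Sigma_\infty$. At each point of this plane $\omega^\pm(B_r)=O(r^m)$ for all $m$, which rules out doubling.

Let $B$ be a ball centered on the plane. Cut $J_j$ into layers of width $2\pi/k_{j+1}$ in the direction $x_{j+1}$, and project each layer along that direction. For large $j$ this gives
$$\mathcal H^2(\Sigma\cap B\cap J_j)\ge c_BW_j\longrightarrow\infty.$$
Finally, the $\rho$-neighborhood of $\Sigma$ contains every $J_j$ with $k_j\ge2\pi/\rho$. By (5.10), its intersection with $B$ has volume at least $c_B/\log(1/\rho)$ for small $\rho$. So $\Sigma\cap B$ has upper Minkowski dimension $3$. ∎
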